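\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nm}{nm}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\rK}{\widetilde{K}_0}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
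\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\title{Tambara functors and the equivariant Serre problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Tambara functors, projective modules, equivariant vector bundles}
\subjclass[2020]{55P91, 14R20, 19A13, 19A22}

\begin{document}

\begin{abstract}
We study Serre's problem on projective modules for polynomial Tambara functors. Over the complex numbers this is the classical equivariant Serre problem, and our main result determines the groups for which it has a positive answer: every nonabelian reductive group, and in particular every nonabelian finite group, has nontrivial equivariant vector bundles over some representation. In contrast, we prove that the stable form of Serre's problem has a positive answer over every Tambara field, in every characteristic. Finally, we determine the Tambara fields over which all finitely generated projective modules are free, answering a question of Chan.
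\end{abstract}

\maketitle

\section{Introduction}

Tambara functors play the part of commutative rings in equivariant algebra. They were introduced in \cite{Tambara}, and they enter homotopy theory as the zeroth homotopy groups of equivariant commutative ring spectra \cite{Brun}. For a finite group $G$, a $G$-Tambara functor $T$ assigns a commutative ring $T(G/H)$ to each subgroup $H\leq G$, and relates these rings by restriction, transfer, norm, and conjugation maps.

In commutative algebra, finitely generated projective modules are free over fields, over local rings, and over polynomial rings with coefficients in a field. The last of these statements is the solution of Serre's problem by Quillen and Suslin \cite{Quillen,Suslin}. For multiplicatively cohomological Tambara functors, Chan recently used Nakayama's lemma to reduce the local case to the case of Tambara fields, and asked for which further Tambara fields the statement holds \cite{Chan}. This paper concerns the polynomial case and the case of fields.

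For a finite $G$-set $X$, let $T[X]$ be the polynomial Tambara functor over $T$ with generators $X$. Projective modules over a Tambara field $F$ need not be free, so Serre's problem asks instead whether every finitely generated projective $F[X]$-module is \emph{extended}, that is, obtained from a projective $F$-module by base change. When $F$ is the constant Tambara functor $\ul{\bbC}$, these projective modules are the algebraic $G$-vector bundles over the permutation representation $\bbC^X$. We are thus led to an older question, which makes sense for any complex reductive group $G$. The \emph{equivariant Serre problem} asks whether every algebraic $G$-vector bundle over a representation $V$ is \emph{trivial}, meaning isomorphic to $V\times U$ for a representation $U$.

Bass and Haboush proved that such bundles are stably trivial \cite{BH}. Schwarz found the first nontrivial ones \cite{Schwarz}, and Knop showed that they exist for every \emph{connected} nonabelian reductive group \cite{Knop}. Masuda, Moser-Jauslin, and Petrie proved that there are none when $G$ is abelian \cite{MMP96}. Among finite groups, nontrivial bundles have been found for particular families, including dihedral groups and $S_3$ \cite{MMP91,MP,FMJ}, but to our knowledge the case of a general finite group has remained open. Our main result completes the classification.

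\begin{introtheorem}\label{thm:A}
Let $G$ be a complex reductive group, not necessarily connected. All algebraic $G$-vector bundles over all representations of $G$ are trivial if and only if $G$ is abelian. If $G$ is nonabelian, then some representation carries uncountably many pairwise non-isomorphic $G$-vector bundles with the same fiber at the origin. If $G$ is moreover finite, one may take the regular representation.
\end{introtheorem}

The positive half is the theorem of \cite{MMP96}; the new content is the construction of the bundles. For nonsolvable finite groups it uses a theorem of Le, Moori, and Tong-Viet \cite{LMT}, which depends on the classification of finite simple groups. For Tambara functors we conclude that the Quillen--Suslin theorem fails already in one variable as soon as $G$ is nonabelian.

\begin{introtheorem}\label{thm:B}
For a finite group $G$, the following are equivalent:
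\begin{enumerate}
\item $G$ is abelian;
\item for every finite $G$-set $X$, every finitely generated projective $\ul{\bbC}[X]$-module is extended;
\item every finitely generated projective $\ul{\bbC}[G/e]$-module is extended.
\end{enumerate}
\end{introtheorem}

Long before the work of Quillen and Suslin, Serre deduced from Hilbert's syzygy theorem that projective modules over polynomial rings are stably free. This argument is unavailable for the coefficients of most interest in topology: for odd $p$, even the constant $C_p$-Tambara functor $\ul{\bbF}_p$ has infinite global dimension \cite{BSW}. Our next result is that Serre's conclusion nevertheless holds for all groups and in all characteristics.

\begin{introtheorem}\label{thm:C}
Let $G$ be a finite group, $F$ a $G$-Tambara field, and $X$ a finite $G$-set. Then $K_0(F)\to K_0(F[X])$ is an isomorphism. In particular, every finitely generated projective $F[X]$-module becomes extended after adding a finite free module.
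\end{introtheorem}

In place of the syzygy theorem we use the Farrell--Jones conjecture for virtually abelian groups, which is a theorem \cite{BFL}.

It remains to understand projective modules over $F$ itself. Choose a maximal ideal of $F(G/e)$, with residue field $L$. Let $D\leq G$ be its stabilizer and let $I\leq D$ be the kernel of the action on $L$. Let $p$ be the characteristic exponent of $L$, so that in characteristic zero a $p$-group is a trivial group. Call an $I$-set \emph{$D$-stable} if its isomorphism class is fixed under conjugation by $D$.

\begin{introtheorem}\label{thm:D}
Every finitely generated projective module over a Tambara field $F$ is free if and only if $I$ is a $p$-group and every $D$-stable finite $I$-set is the restriction of a $G$-set.
\end{introtheorem}

The closest earlier results on $K_0$ are those of Chan and Wisdom for cyclic $p$-groups \cite{CW,Wisdom}; we compare them with Theorem~\ref{thm:D} in Remark~\ref{rem:comparison}. Combining Theorem~\ref{thm:D} with \cite{Chan}, we find for example that finitely generated projective modules over the constant $G$-Tambara functor $\ul{\bbZ}_p$ are all free exactly when $G$ is a $p$-group.

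We do not settle the unstable problem when the characteristic divides $|G|$. For a $p$-group $G$, Theorems~\ref{thm:C} and~\ref{thm:D} show that finitely generated projective $\ul{\bbF}_p[X]$-modules are stably free, and it would be interesting to know whether they are free.

\medskip
\noindent\textbf{Organization:} Section~\ref{sec:background} collects the background on Tambara functors. Section~\ref{sec:reduction} reduces Theorem~\ref{thm:A} to representation theory, and Section~\ref{sec:proof} finishes the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}. A reader interested only in Theorem~\ref{thm:A} can read these two sections on their own. Theorem~\ref{thm:C} is proved in Section~\ref{sec:stable}. Section~\ref{sec:fields} contains the proof of Theorem~\ref{thm:D} and its application to local Tambara functors.

\section{Tambara functors}\label{sec:background}

In this section $G$ is a finite group. We follow the conventions of \cite{Chan}, and refer to \cite{Tambara,Strickland} for the foundations. From now on all projective modules are finitely generated.

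\subsection{Projective modules}

For a Tambara functor $T$ and a finite $G$-set $Y$, the \emph{free} module $T_Y$ represents evaluation at $Y$. The projective $T$-modules are the summands of the $T_Y$, and $K_0(T)$ is their Grothendieck group. We have
\[
\Hom_T(T_Y,T_Z)\cong T(Y\times Z),
\]
and composition is matrix multiplication: restrict to $Y\times Z\times Z'$, multiply, and transfer to $Y\times Z'$ \cite[Chapter 3]{Bouc}.

\begin{example}\label{ex:FP}
Let $R$ be a commutative ring with $G$-action, and let $R\rtimes G$ be the twisted group ring. Write $R\{Y\}$ for the $R\rtimes G$-module with $R$-basis $Y$. The fixed point Tambara functor has $\FP(R)(G/H)=R^H$, so $\FP(R)(Y\times Z)$ consists of the equivariant maps $R\{Y\}\to R\{Z\}$. As in Yoshida's theorem \cite{Yoshida}, evaluation at $G/e$ is therefore an equivalence from projective $\FP(R)$-modules to summands of the modules $R\{Y\}$. If $|G|$ is invertible in $R$, these summands are exactly the $G$-vector bundles on $\operatorname{Spec}R$.
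\end{example}

The \emph{geometric fixed points} $\Phi^HT$ are the quotient of $T(G/H)$ by the transfers from proper subgroups of $H$. The Weyl group $W_G(H)$ acts on this ring. The next lemma is standard.

\begin{lemma}\label{lem:strata}
Let $H_1,\dots,H_r$ represent the conjugacy classes of subgroups of $G$, listed by increasing order. Let $Y_j=\coprod_{i\leq j}G/H_i$ and $E_j=\End_T(T_{Y_j})$, and let $\epsilon\in E_j$ be the projection onto $T_{Y_{j-1}}$. Then
\[
K_0(T)\cong K_0(E_r),\qquad \epsilon E_j\epsilon=E_{j-1},\qquad E_j/E_j\epsilon E_j\cong \Phi^{H_j}T\rtimes W_G(H_j).
\]
\end{lemma}

\begin{proof}
Only the last claim needs an argument. Put $H=H_j$. The ring in question is the quotient of $T(G/H\times G/H)$ by the span of the composites through the $T_{G/H_i}$ with $i<j$. Such a composite is a transfer from $G/H\times G/H_i\times G/H$, all of whose stabilizers have order less than $|H|$. Conversely, a transfer along any map $G/K\to G/H\times G/H$ factors through $T_{G/K}$. So we are dividing by all transfers from orbits $G/K$ with $|K|<|H|$. The orbits of $G/H\times G/H$ which survive are the graphs of the automorphisms of $G/H$. Each contributes a copy of $\Phi^HT$, and composition gives the twisted group ring.
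\end{proof}

\subsection{Polynomial Tambara functors}

Let $A_G[X]$ be the free Tambara functor on a finite $G$-set $X$. Its value at $Z$ is the Grothendieck group of diagrams $X\leftarrow U\to W\to Z$ of finite $G$-sets \cite{Tambara}. We set $T[X]=T\boxtimes A_G[X]$. Say that a diagram has degree $n$ if every fiber of $U\to W$ has $n$ elements. This makes $T[X]$ a graded Green functor with $T$ in degree zero.

\begin{lemma}\label{lem:phi}
The ring $\Phi^H(T[X])$ is a polynomial ring over $\Phi^HT$ on finitely many variables of positive degree, which are permuted by $W_G(H)$. For $H=e$ the set of variables is $X$.
\end{lemma}

\begin{proof}
The formula for the box product recalled in \cite[Section 2]{Chan} shows that $\Phi^H$ takes box products to tensor products, so we may assume $T=A_G$. Modulo transfers, $A_G[X](G/H)$ has a basis given by the diagrams with $W=G/H$, that is, by the isomorphism classes of finite $H$-sets over $X$. These multiply by disjoint union. The variables are the transitive $H$-sets over $X$.
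\end{proof}

\begin{proposition}\label{prop:dictionary}
Projective $\ul{\bbC}[X]$-modules are equivalent to algebraic $G$-vector bundles over $\bbC^X$. The extended modules correspond to the trivial bundles.
\end{proposition}

\begin{proof}
In $\ul{\bbC}[X]$ we have $\tr^H_e\res^H_e=|H|$ by Frobenius reciprocity, and $\res^H_e\tr^H_e=\sum_{h\in H}h$. Since $|H|$ is invertible, $\res^H_e$ is an isomorphism onto the $H$-fixed points. By Lemma~\ref{lem:phi}, $\ul{\bbC}[X]$ is thus the fixed point functor of the coordinate ring of $\bbC^X$. Now apply Example~\ref{ex:FP} to this ring and to $\bbC$.
\end{proof}

\subsection{Tambara fields}\label{subsec:fields}

A \emph{Tambara field} is a nonzero Tambara functor $F$ with no nonzero proper ideal. Its restriction maps are injective, and $R=F(G/e)$ has no nonzero proper $G$-invariant ideal; see \cite{Nakaoka} or \cite[Section 5]{Chan}. Fix a maximal ideal $\mf{n}\subset R$, put $L=R/\mf{n}$, and define $D$, $I$, and $p$ as in the introduction. The conjugates of $\mf{n}$ intersect in zero, so $R\cong\prod_{gD\in G/D}R/g\mf{n}$. Consequently $M\mapsto M/\mf{n}M$ is an equivalence from $R\rtimes G$-modules to $L\rtimes D$-modules.

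Let $q$ be the largest power of $p$ dividing $|G|$, and let $R^{(q)}\subseteq R$ be the subring of $q$-th powers. It is isomorphic to $R$ as a ring with $G$-action.

\begin{lemma}\label{lem:sandwich}
We have $\FP(R^{(q)})\subseteq F\subseteq\FP(R)$. Each $F(G/H)$ is a finite product of fields.
\end{lemma}

\begin{proof}
The second inclusion is the injectivity of restriction. Each $F(G/H)$ contains the prime field; in characteristic zero this is because it contains $\nm^H_e(1/n)=n^{-|H|}$. Let $r\in R^H$ and let $P$ be a Sylow $p$-subgroup of $H$. Then $\tr^H_P\nm^P_e(r)=|H/P|\,r^{|P|}$, so $r^q\in F(G/H)$. This gives the first inclusion. It follows that $F(G/H)$ is integral over a finite product of fields. It is also reduced and has finitely many idempotents, which proves the last claim.
\end{proof}

\section{A reduction to representation theory}\label{sec:reduction}

In this section $G$ is a complex reductive group, and representations are algebraic and finite dimensional. We give two conditions on an irreducible representation $S$, each of which produces a family of bundles over a subrepresentation $V\subseteq\End(S)$.

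We write $\mathbf{U}$ for the trivial bundle $V\times U$. A map $\mathbf{U}\to\mathbf{U}'$ is an equivariant polynomial map $V\to\Hom(U,U')$. Since $G$ is reductive and $V$ is affine, every surjection of $G$-vector bundles over $V$ splits. Following Masuda and Petrie \cite{MP}, we obtain our bundles as kernels of surjections between trivial ones. The idea of distinguishing such kernels by determinants over fixed loci also goes back to \cite{MMP91,MP}. We use it in the following infinitesimal form.

\begin{lemma}\label{lem:trace}
Let $a\colon V\to \mathrm{GL}(U)$ be an equivariant polynomial map with $a(0)=1$ and linear term $a_1$. If an irreducible representation $S$ occurs exactly once in $U$, then the component $S\to S$ of $a_1(v)$ is zero for all $v\in V$.
\end{lemma}

\begin{proof}
We claim that $\trace(g\,a_1(v))=0$ for all $g\in G$ and $v\in V$. A maximal compact subgroup is Zariski dense in $G$, so we may assume that $g$ acts semisimply on $U$ and $V$.

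Suppose first that $gv=v$. Then $a(tv)$ commutes with $g$, and so preserves each eigenspace of $g$ on $U$. Its determinant on such an eigenspace is a polynomial in $t$ without zeros, and hence is constant. Differentiating at $t=0$ shows that $a_1(v)$ has trace zero on each eigenspace, so $\trace(g\,a_1(v))=0$. Next, equivariance gives $\trace(g\,a_1(gv))=\trace(g\,a_1(v))$ for every $v$, so the claim also holds on $(g-1)V$. Since $V=V^g\oplus(g-1)V$, it holds everywhere.

By the density theorem, the linear span of $G$ in $\End(U)$ contains every endomorphism of $S$, extended by zero on the other isotypic components. The component of $a_1(v)$ in $\End(S)$ is therefore orthogonal to all of $\End(S)$ under the trace form.
\end{proof}

\begin{definition}
Let $S$ be an irreducible representation of $G$. A closed subgroup $H\leq G$ \emph{isolates} $S$ if it has finite index and there is an irreducible representation $\tau$ of $H$ such that $\Ind_H^G\tau$ is a direct sum of copies of $S$.
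\end{definition}

The point of the definition is that, at a closed orbit whose stabilizer does not isolate $S$, the bundle $\mathbf{S}$ is generated by the other irreducible representations.

\begin{lemma}\label{lem:generation}
Let $V$ be a representation and $S$ an irreducible representation. There is a representation $U$ not containing $S$, and a map $\phi\colon\mathbf{U}\to\mathbf{S}$, such that $\phi(v)$ is surjective whenever the orbit of $v$ is closed and the stabilizer of $v$ does not isolate $S$.
\end{lemma}

\begin{proof}
Consider all maps $\mathbf{U}\to\mathbf{S}$ with $U$ not containing $S$. Since $\bbC[V]$ is Noetherian, there is one such map $\phi$ whose image, as a submodule of $\bbC[V]\otimes S$, contains the images of all the others.

Let $v$ be as in the statement. Its stabilizer $H$ is reductive by Matsushima's theorem, so it suffices to show that the image of $\phi(v)$ contains each irreducible $H$-subrepresentation $\tau\subseteq S$. The induced module $\Ind_H^G\tau$ is the space of sections of a nonzero vector bundle on the affine variety $G/H$. It contains an irreducible representation $S'$ with the finite multiplicity $\dim\Hom_H(S',\tau)$. If only $S$ occurred, it would be finite dimensional, so $G/H$ would be finite and $H$ would isolate $S$.

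Hence there are an irreducible $S'\not\cong S$ and an $H$-map $S'\to S$ with image $\tau$. This $H$-map is the value at $v$ of an equivariant map $Gv\to\Hom(S',S)$. Since $Gv$ is closed and $G$ is reductive, the latter extends to an equivariant polynomial map on $V$. By the choice of $\phi$, the image of $\phi(v)$ contains $\tau$.
\end{proof}

\begin{proposition}\label{prop:first}
Let $S$ be an irreducible representation and let $V\subseteq\End(S)$ be a nonzero subrepresentation. Suppose that every $v\in V$ whose stabilizer isolates $S$ is nilpotent. Then there are pairwise non-isomorphic $G$-vector bundles $E_c$ over $V$, for $c\in\bbC$, with the same fiber at the origin.
\end{proposition}

\begin{proof}
Take $U$ and $\phi$ from Lemma~\ref{lem:generation}, and define
\[
\Psi_c\colon\mathbf{S}\oplus\mathbf{U}\to\mathbf{S},\qquad \Psi_c(v)=(1+cv,\ \phi(v)).
\]
The set of $v$ at which $\Psi_c$ is not surjective is closed and $G$-stable. If nonempty, it contains a closed orbit $Gv$. But if the stabilizer of $v$ isolates $S$ then $1+cv$ is invertible, and otherwise $\phi(v)$ is surjective. Thus $\Psi_c$ is surjective, and its kernel $E_c$ is a $G$-vector bundle. Schur's lemma gives $\phi(0)=0$, so the fiber of $E_c$ at the origin is $U$.

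Suppose that $E_c\cong E_{c'}$. Splitting both surjections, we obtain an automorphism $a$ of $\mathbf{S}\oplus\mathbf{U}$ with $\Psi_{c'}a=\Psi_c$. Let $\alpha\colon\mathbf{S}\to\mathbf{S}$ and $\beta\colon\mathbf{S}\to\mathbf{U}$ be the components of $a$ on $\mathbf{S}$. Then
\[
(1+c'v)\,\alpha(v)+\phi(v)\beta(v)=1+cv.
\]
By Schur's lemma $a(0)$ is block diagonal, so $\phi\beta$ vanishes to second order at the origin. Hence $\alpha(0)=1$ and the linear term of $\alpha$ is $(c-c')v$. Lemma~\ref{lem:trace}, applied to $a(0)^{-1}a$, says that this linear term is zero. Since $V\neq0$, we get $c=c'$.
\end{proof}

Groups with central commutator subgroup require a different construction. Here the endomorphisms of $\mathbf{S}$ form a quantum plane, and we use stably free ideals of the kind found by Ojanguren and Sridharan \cite{OS} and by Stafford \cite{Stafford}.

\begin{proposition}\label{prop:second}
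Suppose that $G$ is nonabelian and that $[G,G]$ is central. Then there is a sum $V$ of two distinct one-dimensional representations, and there are pairwise non-isomorphic $G$-vector bundles $E_c$ over $V$, for $c\in\bbC^\times$, with the same fiber at the origin.
\end{proposition}

\begin{proof}
Choose two elements of $G$ and an irreducible representation $S$ on which they act by noncommuting operators $u$ and $w$. Commutators act on $S$ by scalars. Thus $uw=\zeta wu$ for some $\zeta\neq1$, and taking determinants gives $\zeta^d=1$, where $d=\dim S$. For the same reason $\bbC u$ and $\bbC w$ are subrepresentations of $\End(S)$. They are not isomorphic, since conjugation by $u$ fixes $u$ but not $w$.

Let $V=\bbC u\oplus\bbC w$. The two projections $x,y\colon V\to\End(S)$ are endomorphisms of $\mathbf{S}$. By Schur's lemma, the endomorphisms of $\mathbf{S}$ which are homogeneous of bidegree $(i,j)$ on $V$ are the multiples of $x^iy^j$. Therefore
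\[
\Lambda:=\End(\mathbf{S})=\bbC\langle x,y\rangle/(xy-\zeta yx).
\]
This ring is a domain, on which the degree in $x$ is additive.

Let $E_c$ be the kernel of $(1-cx,\ y-1)\colon\mathbf{S}\oplus\mathbf{S}\to\mathbf{S}$. This map is surjective at each point. Indeed, a linear form $\xi$ vanishing on its image satisfies $c\xi x=\xi=\xi y$, so that $\xi=c\xi xy=\zeta c\xi yx=\zeta\xi$. Thus $E_c$ is a $G$-vector bundle, with fiber $S$ at the origin. As a right $\Lambda$-module,
\[
\Hom(\mathbf{S},E_c)\cong J_c:=\{f\in\Lambda : (1-cx)f\in(1-y)\Lambda\}.
\]
The module $\Lambda/(1-y)\Lambda$ has a basis given by the classes $m_i$ of $x^i$, with $m_ix=m_{i+1}$ and $m_iy=\zeta^im_i$. The right ideal $J_c$ is the annihilator of $m_0-cm_1$. In particular, $J_c\cap\bbC[y]$ is generated by $h=(1-y)(\zeta-y)$, and it contains the central element $z=1-y^d$.

Suppose that $\theta\colon J_c\to J_{c'}$ is an isomorphism. For $f\in J_c$ we have
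\begin{equation}\label{eq:theta}
\theta(f)z=\theta(fz)=\theta(zf)=\theta(z)f.
\end{equation}
So $\theta$ raises the degree in $x$ by the constant $\deg_x\theta(z)$, which is zero because $h$ is in the image. Hence $\theta$ restricts to a $\bbC[y]$-linear automorphism of $h\bbC[y]$, which must be multiplication by a scalar. By \eqref{eq:theta}, $\theta$ is multiplication by this scalar on all of $J_c$, and so $J_c=J_{c'}$. Finally, the element $f=(1-y)-c(\zeta-y)x$ satisfies
\[
(m_0-c'm_1)f=(c-c')(1-\zeta)m_1.
\]
It therefore lies in $J_c$, and it lies in $J_{c'}$ only if $c=c'$.
\end{proof}

\section{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:proof}

We now show that every nonabelian reductive group has a quotient to which one of the two constructions applies. We start with groups whose identity component $G^\circ$ is not central. This case includes the connected groups treated in \cite{Knop}.

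\begin{lemma}\label{lem:connected}
If $G^\circ$ is not central in $G$, then the hypothesis of Proposition~\ref{prop:first} holds for some $S$ and $V$.
\end{lemma}

\begin{proof}
Irreducible representations separate the points of $G$, so there is one, say $S$, on which $G^\circ$ does not act by scalars. Let $V$ be a $G$-stable complement to $\End(S)^{G^\circ}$ in $\End(S)$. Then $V\neq0$. A subgroup which isolates $S$ contains $G^\circ$, and so fixes no nonzero element of $V$.
\end{proof}

For finite groups we need two results from character theory.

\begin{theorem}[{\cite{LMT}}]\label{thm:LMT}
Let $G$ be a finite group. Suppose that for every nonlinear irreducible character $\chi$ of $G$, some multiple of $\chi$ is induced from an irreducible character of a proper subgroup. Then $G$ is solvable.
\end{theorem}

\begin{lemma}[{\cite[Lemma 12.3]{Isaacs}}]\label{lem:Isaacs}
Let $G$ be a nonabelian finite solvable group in which $[G,G]$ is the unique minimal normal subgroup. Then either $[G,G]$ is central, or $G$ is a Frobenius group with abelian kernel $[G,G]$ and abelian, hence cyclic, complement.
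\end{lemma}

\begin{corollary}\label{cor:nonsolvable}
If $G$ is finite and not solvable, then the hypothesis of Proposition~\ref{prop:first} holds for some $S$ and some irreducible $V$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:LMT} there is an irreducible $S$ with $\dim S>1$ which is isolated by no proper subgroup. Since $\End(S)^G$ is one-dimensional, $\End(S)$ has a nontrivial irreducible subrepresentation $V$. The only element of $V$ with stabilizer $G$ is zero.
\end{proof}

In the two cases so far, zero was the only element of $V$ whose stabilizer isolates $S$. For Frobenius groups such as $A_4$ this is no longer so, and we use nilpotence.

\begin{lemma}\label{lem:Frobenius}
If $G$ is a Frobenius group as in Lemma~\ref{lem:Isaacs}, then the hypothesis of Proposition~\ref{prop:first} holds for some $S$ and some irreducible $V$.
\end{lemma}

\begin{proof}
Write $G=N\rtimes\langle\gamma\rangle$, where $N=[G,G]$ and $\gamma$ has order $d\geq2$. The complement acts freely on the nontrivial characters of $N$. Inducing one of them gives an irreducible representation $S$ with a basis $s_i$, for $i\in\bbZ/d$, such that $\gamma s_i=s_{i+1}$ and $N$ acts on the $s_i$ by distinct nontrivial characters $\lambda_i$.

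Let $V\subseteq\End(S)$ consist of the operators $v$ of the form $v(s_i)=a_is_{i+1}$. The group $N$ acts on the coordinate lines of $V$ by the characters $\mu_i=\lambda_{i+1}\lambda_i^{-1}$. These are nontrivial and form one orbit under $\gamma$, so they are distinct and $V$ is irreducible. Their common kernel is a normal subgroup of $G$ properly contained in $N$, and hence is trivial.

Suppose that $v\in V$ is not nilpotent. Since $v^d=\prod_ia_i$, every $a_i$ is nonzero, so the stabilizer $H$ of $v$ meets $N$ trivially. By the double coset formula, any representation induced from $H$ is then free over $\bbC[N]$. Since $S^N=0$, the subgroup $H$ does not isolate $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $G$ is abelian, every $G$-vector bundle over a representation is trivial by \cite{MMP96}. Let $G$ be nonabelian. A trivial bundle is determined by its fiber at the origin, so it suffices to construct the uncountable family. Non-isomorphic bundles for a quotient of $G$ remain non-isomorphic as bundles for $G$.

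If $G^\circ$ is not central, apply Lemma~\ref{lem:connected} and Proposition~\ref{prop:first}. If $G^\circ$ is central and $G/G^\circ$ is abelian, then $[G,G]$ is central and Proposition~\ref{prop:second} applies. In the remaining case $G$ has a nonabelian finite quotient, and we pass to one of minimal order. Its commutator subgroup is its unique minimal normal subgroup. If this quotient is not solvable, apply Corollary~\ref{cor:nonsolvable} and Proposition~\ref{prop:first}. If it is solvable, then by Lemma~\ref{lem:Isaacs} we may apply either Proposition~\ref{prop:second}, or Lemma~\ref{lem:Frobenius} and Proposition~\ref{prop:first}.

When $G$ is finite, the base $V$ so obtained is multiplicity free, and hence is a direct summand of the regular representation. Pull the bundles back along the projection onto $V$. They remain non-isomorphic, since restriction to $V$ recovers them.
\end{proof}

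\begin{proof}[Proof of Theorem~\ref{thm:B}]
Combine Theorem~\ref{thm:A} with Proposition~\ref{prop:dictionary}, noting that $\bbC^{G/e}$ is the regular representation.
\end{proof}

\section{The stable Serre problem}\label{sec:stable}

In this section $G$ is again finite, and we prove Theorem~\ref{thm:C}. For a nonnegatively graded ring $A$, write
\[
\rK(A)=\ker\bigl(K_0(A)\to K_0(A_0)\bigr),
\]
so that $K_0(A)\cong K_0(A_0)\oplus\rK(A)$. This group is unchanged when we divide by a homogeneous nilpotent ideal.

\begin{lemma}\label{lem:idempotent}
Let $\epsilon\in A_0$ be an idempotent. If $\rK(\epsilon A\epsilon)$ and $\rK(A/A\epsilon A)$ vanish, then so does $\rK(A)$.
\end{lemma}

\begin{proof}
We recall why the complex $K_0(\epsilon A\epsilon)\to K_0(A)\to K_0(A/A\epsilon A)$ is exact. An element in the kernel of the second map has the form $[P]-[Q]$, where $P$ and $Q$ are isomorphic modulo $A\epsilon A$. Lift an isomorphism to $f\colon P\to Q$. Since $Q=f(P)+A\epsilon Q$, the map $f$ extends to a surjection $P\oplus(A\epsilon)^n\to Q$. Its kernel $P'$ is projective and vanishes modulo $A\epsilon A$, so it is a summand of some $(A\epsilon)^m$. Hence $[P]-[Q]=[P']-n[A\epsilon]$ comes from $K_0(\epsilon A\epsilon)$.

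This sequence is natural for the maps $A_0\to A\to A_0$. The corresponding sequence of groups $\rK$ is therefore a direct summand of it, and is exact.
\end{proof}

We will need to control negative $K$-groups as well. Call $A$ \emph{good} if $\rK(A[\bbZ^n])=0$ for all $n\geq0$, where the Laurent variables have degree zero. Since $K_{-n}(A)$ is a natural summand of $K_0(A[\bbZ^n])$, a good ring has $K_i(A_0)\cong K_i(A)$ for all $i\leq0$. By Lemma~\ref{lem:idempotent}, $A$ is good whenever $\epsilon A\epsilon$ and $A/A\epsilon A$ are.

\begin{example}\label{ex:good}
A ring concentrated in finitely many degrees is good, since its positive part is nilpotent. A twisted polynomial ring $B[t;\sigma]$ is good if $B$ is an Artinian ring in degree zero, $\sigma$ is an automorphism, and $t$ has positive degree. To see this, divide by the nilpotent ideal generated by the radical of $B$. Then $B[\bbZ^n]$ is regular Noetherian, and $K_0$ of such a ring is unchanged by twisted polynomial extension \cite{FH}.
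\end{example}

Suppose that a group $\Gamma$ acts on an additive category $\cA$. For $H\leq\Gamma$, let $\cA[H]$ be the category with the same objects and with
\[
\Hom_{\cA[H]}(M,M')=\bigoplus_{h\in H}\Hom_{\cA}(hM,M').
\]
The nonconnective $K$-theory spectra $\mathbf{K}(\cA[H])$ are, up to equivalence, the values of a functor on the orbit category of $\Gamma$, which is natural in $\cA$ \cite{BR}. We use the following case of the Farrell--Jones conjecture with coefficients.

\begin{theorem}[{\cite{BFL}}]\label{thm:FJ}
If $\Gamma$ has a finitely generated abelian subgroup of finite index, then the assembly map
\[
\hocolim_{\Gamma/H}\mathbf{K}(\cA[H])\to\mathbf{K}(\cA[\Gamma])
\]
is an equivalence, where the colimit is over the orbits with $H$ virtually cyclic.
\end{theorem}

This theorem is commonly used to compute $K_0$ of group rings, as in \cite{BLR}. To reach polynomial rings, we apply it to a category built from a partially ordered set.

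Let $R$ be a commutative Artinian ring with $G$-action and let $X$ be a finite $G$-set. Order $\bbZ^X$ coordinatewise, and write $|m|$ for the sum of the coordinates of $m\in\bbZ^X$. The group $\Gamma=\bbZ^X\rtimes G$ acts on $\bbZ^X$ by translations and permutations, preserving the order. Let $\cA$ be the additive category whose objects are finite formal sums of points of $\bbZ^X$, with $\Hom(m,m')=R$ if $m\geq m'$ and $\Hom(m,m')=0$ otherwise. Composition is multiplication in $R$. Let $\cA_0\subseteq\cA$ be the subcategory with no nonzero maps between distinct points. The group $\Gamma$ acts on both categories, acting on $R$ through $G$.

\begin{lemma}\label{lem:vc}
If $H\leq\Gamma$ is virtually cyclic, then $K_i(\cA_0[H])\to K_i(\cA[H])$ is an isomorphism for $i\leq0$.
\end{lemma}

\begin{proof}
For a finite set $\Omega\subset\bbZ^X$, let $A_\Omega$ be the endomorphism ring in $\cA[H]$ of the sum of the points of $\Omega$. It has an $R$-basis consisting of the maps $h\colon m\to m'$ with $h\in H$, $m,m'\in\Omega$, and $hm\geq m'$. Giving such a map the degree $|hm|-|m'|$ makes $A_\Omega$ a graded ring, whose degree zero part is the corresponding endomorphism ring in $\cA_0[H]$. Points in the same $H$-orbit are isomorphic in $\cA_0[H]$, and $K$-theory commutes with filtered unions. It therefore suffices to show that $A_\Omega$ is good for a directed family of sets $\Omega$ whose union meets every $H$-orbit.

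The translations in $H$ form a subgroup $\bbZ w$ of finite index. If $w=0$, or if $w$ has coordinates of both signs, then for given $m$ and $m'$ only finitely many $h\in H$ satisfy $hm\geq m'$. In this case every $A_\Omega$ is concentrated in finitely many degrees, and we are done. So assume that $w\geq0$ and $w\neq0$.

We first deal with the coordinates on which $w$ vanishes. Conjugation by $H$ preserves both $\bbZ w$ and positivity, so it fixes $w$. Let $X_0=\{x\in X:w_x=0\}$, and let $\pi\colon\bbZ^X\to\bbZ^{X_0}$ be the projection. The group $H$ acts on $\bbZ^{X_0}$ through the finite group $H/\bbZ w$, and hence preserves the sum of the coordinates there. Fix representatives for the orbits of this action, and consider only sets $\Omega$ which project to these representatives. If $m,m'\in\Omega$ and $hm\geq m'$, then $|\pi m|\geq|\pi m'|$, and equality forces $h\pi m=\pi m'=\pi m$. Thus the maps between distinct fibers of $\pi$ span a homogeneous nilpotent ideal of $A_\Omega$, and the quotient is the product of the rings $A_{\Omega\cap\pi^{-1}(z)}$. We may therefore work in a single fiber $\pi^{-1}(z)$, and replace $H$ by the stabilizer of $z$, which contains $w$.

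We will find a point $m_z$ in this fiber such that $A_\Omega$ is good whenever $m_z\in\Omega\subset\pi^{-1}(z)$. This will finish the proof. The formula $\deg h=|hm|-|m|$ defines a homomorphism $H\to\bbZ$, independent of $m$, with $\deg w>0$. Its kernel $N$ is finite, and $H=N\rtimes\langle\gamma\rangle$ with $\deg\gamma>0$. Choose any $m\in\pi^{-1}(z)$ and take the coordinatewise maximum
\[
m_z=\max\{hm : h\in H,\ \deg h\leq0\}.
\]
The maximum exists because this set is a finite union of sets of the form $\{m'-jw:j\geq0\}$. Since $\Gamma$ preserves maxima, $hm_z\geq m_z$ whenever $\deg h\geq0$, and the converse is clear. So if $\epsilon\in A_\Omega$ is the projection onto $m_z$, then $\epsilon A_\Omega\epsilon$ is a twisted polynomial ring in $\gamma$ over the Artinian ring $R\rtimes N$. It is good by Example~\ref{ex:good}.

Since $w$ is strictly positive outside $X_0$, there is a $j\geq0$ such that $m+jw\geq m_z$ and $m_z+jw\geq m$ for all $m\in\Omega$. Let $t\in H$ be translation by $jw$. Any basis element $h\colon m\to m'$ with $\deg h\geq2\deg t$ factors as
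\[
m\xrightarrow{\ t\ }m_z\xrightarrow{\ t^{-1}ht^{-1}\ }m_z\xrightarrow{\ t\ }m'.
\]
Hence $A_\Omega/A_\Omega\epsilon A_\Omega$ is concentrated in finitely many degrees. By Example~\ref{ex:good} and Lemma~\ref{lem:idempotent}, $A_\Omega$ is good.
\end{proof}

\begin{proposition}\label{prop:twisted}
Let $R$ be a commutative Artinian ring with $G$-action, and let $R[X]$ be the polynomial ring on a finite $G$-set $X$. Then $K_0(R\rtimes G)\to K_0(R[X]\rtimes G)$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $\mathbf{C}(H)$ be the cofiber of $\mathbf{K}(\cA_0[H])\to\mathbf{K}(\cA[H])$. By Lemma~\ref{lem:vc}, $\pi_i\mathbf{C}(H)=0$ for $i\leq0$ when $H$ is virtually cyclic. This vanishing is preserved by homotopy colimits, so it also holds for $H=\Gamma$, by Theorem~\ref{thm:FJ} applied to $\cA_0$ and $\cA$.

In $\cA_0[\Gamma]$ and $\cA[\Gamma]$ every point is isomorphic to $0\in\bbZ^X$. The endomorphism rings of this point are $R\rtimes G$ and $R[X]\rtimes G$, respectively. So the map in the statement is surjective. It is injective because the first ring is a retract of the second.
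\end{proof}

\begin{theorem}\label{thm:stable}
Let $T$ be a $G$-Tambara functor such that every $\Phi^HT$ is Artinian. Then $K_0(T)\to K_0(T[X])$ is an isomorphism for every finite $G$-set $X$.
\end{theorem}

\begin{proof}
Form the rings $E_j$ of Lemma~\ref{lem:strata} for $T[X]$. They are graded, and their degree zero parts are the corresponding rings for $T$. By Lemma~\ref{lem:phi} and Proposition~\ref{prop:twisted}, applied to the Weyl group, we have
\[
\rK\bigl(\Phi^H(T[X])\rtimes W_G(H)\bigr)=0
\]
for every $H\leq G$. Induction on $j$, using Lemma~\ref{lem:idempotent}, gives $\rK(E_j)=0$. The case $j=r$ is the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Lemma~\ref{lem:sandwich}, Theorem~\ref{thm:stable} applies to $F$. If $P$ is a projective $F[X]$-module, let $P_0$ be its base change along the projection $F[X]\to F$. Then $P$ and the extension of $P_0$ have the same class in $K_0(F[X])$, so they become isomorphic after adding a free module.
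\end{proof}

\section{Tambara fields and local Tambara functors}\label{sec:fields}

We finish by classifying projective modules over a Tambara field $F$, keeping the notation of Section~\ref{subsec:fields}. The \emph{fiber} of a projective $F$-module $P$ is the $L\rtimes D$-module $P(G/e)/\mf{n}P(G/e)$. The fiber of the free module $F_Z$ is $L\{Z\}$.

\begin{lemma}\label{lem:pgroup}
If $I$ is not a $p$-group, then $F$ has a projective module which is not free.
\end{lemma}

\begin{proof}
Choose a nontrivial subgroup $C\leq I$ whose order is invertible in $L$, and put $\epsilon=1-|C|^{-1}\sum_{c\in C}c$. Then $M=(L\rtimes D)\epsilon$ is a nonzero summand of $L\{G\}$. Since $F$ and $\FP(R)$ agree on the free $G$-set $G\times G$, Example~\ref{ex:FP} shows that $M$ is the fiber of a summand of $F_{G/e}$. We have $\Hom(M,L)=\epsilon L=0$, whereas $L\{Z\}$ surjects onto $L$ for every nonempty $Z$. So this summand is not free.
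\end{proof}

Now suppose that $I$ is a $p$-group. Each $L[I]$-module $L\{I/Q\}$ is then indecomposable, and it determines its vertex $Q$ up to conjugacy. By the Krull--Schmidt theorem, the fiber of a projective module $P$ is isomorphic over $L[I]$ to $L\{Y(P)\}$, for a finite $I$-set $Y(P)$ which is unique up to isomorphism. An element of $D$ carries one permutation basis of the fiber to another, so $Y(P)$ is $D$-stable. Note that $Y(F_Z)$ is the restriction of $Z$ to $I$.

For $Q\leq I$, let $Y_Q$ be the disjoint union of the orbits $I/Q'$, where $Q'$ runs over the $D$-conjugates of $Q$ up to conjugacy in $I$. Every $D$-stable finite $I$-set is uniquely a disjoint union of such sets, with $Q$ taken up to conjugacy in $D$.

\begin{theorem}\label{thm:classification}
If $I$ is a $p$-group, then $P\mapsto Y(P)$ is a bijection from isomorphism classes of projective $F$-modules to isomorphism classes of $D$-stable finite $I$-sets.
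\end{theorem}

\begin{proof}
Suppose first that $F=\FP(R)$. By Example~\ref{ex:FP}, taking fibers identifies projective $F$-modules with the summands of the $L\rtimes D$-modules $L\{Z\}$, for finite $G$-sets $Z$.

Galois descent gives $L\{D/I\}\cong L^{\oplus|D/I|}$, so for any $L\rtimes D$-module $M$ we have
\[
(L\rtimes D)\otimes_{L[I]}M\cong L\{D/I\}\otimes_LM\cong M^{\oplus|D/I|}.
\]
By the Krull--Schmidt theorem, a finite dimensional $M$ is therefore determined by its restriction to $L[I]$. This proves injectivity.

For surjectivity, fix $Q\leq I$. Put $W=N_D(Q)/Q$, $W_0=N_I(Q)/Q$, and $n=|W/W_0|$. The elements $w-1$ with $w\in W_0$ generate a nilpotent ideal of $L\rtimes W$, since $W_0$ is a normal $p$-subgroup acting trivially on $L$. The quotient is $L\rtimes(W/W_0)$, which is the ring of $n\times n$ matrices over $L^W$. Lifting idempotents, we see that the regular module of $L\rtimes W$ is a direct sum of $n$ isomorphic modules. Inflating to $N_D(Q)$ and inducing to $D$ gives $L\{D/Q\}\cong M^{\oplus n}$ for some $M$. This $M$ is a summand of $L\{G/Q\}$, so it is the fiber of a projective module $P_Q$. As an $I$-set, $D/Q$ is the disjoint union of $|IN_D(Q)/I|=n$ copies of $Y_Q$. Hence $Y(P_Q)=Y_Q$.

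Now let $F$ be arbitrary. By Lemma~\ref{lem:sandwich} it contains $F_0=\FP(R^{(q)})$, to which the case just proved applies, with the same groups $D$ and $I$. Let $P_Q^F$ be the base change to $F$ of the $F_0$-module $P_Q$. Base change along $F_0\subseteq F\subseteq\FP(R)$ only extends scalars on fibers, so it preserves the invariant $Y$.

We claim that $\End_F(P_Q^F)$ is a local ring. The further base change of $P_Q^F$ to $\FP(R)$ has invariant $Y_Q$, so it is indecomposable by the first case. Its endomorphism ring $E$ is finite dimensional over the field $R^G$, and hence is local. Since $F(Z\times Z)\subseteq\FP(R)(Z\times Z)$ for all $Z$, the ring $\End_F(P_Q^F)$ is a subring of $E$. It contains the field $k=(R^{(q)})^G$, over which every element of $E$ is algebraic. The inverse of a unit of $E$ is thus a polynomial in that unit with coefficients in $k$. So an element of the subring which is invertible in $E$ is invertible in the subring, which proves the claim.

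Every free $F_0$-module is a direct sum of modules $P_Q$, so every free $F$-module is a direct sum of modules $P_Q^F$. By the claim and the Krull--Schmidt--Azumaya theorem, so is every projective $F$-module. Since $Y(P_Q^F)=Y_Q$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
By Lemma~\ref{lem:pgroup} we may assume that $I$ is a $p$-group. Theorem~\ref{thm:classification} then shows that $P$ is free if and only if $Y(P)$ is the restriction of a $G$-set.
\end{proof}

\begin{corollary}
If $I$ is a $p$-group, then for every finite $G$-set $X$ the group $K_0(F[X])$ is isomorphic to the group $A(I)^D$ of invariants in the Burnside ring of $I$.
\end{corollary}

\begin{proof}
Combine Theorems~\ref{thm:C} and~\ref{thm:classification}.
\end{proof}

Recall that a Tambara functor is \emph{local} if it has a unique maximal ideal $\mf{m}$, and \emph{multiplicatively cohomological} if $\nm^K_H\res^K_H(x)=x^{|K/H|}$ for all $H\leq K$ and all $x$.

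\begin{corollary}\label{cor:local}
Let $T$ be a local, multiplicatively cohomological Tambara functor whose residue field satisfies the conditions of Theorem~\ref{thm:D}. Then every projective $T$-module is free.

If $\mathcal{O}$ is a commutative local ring whose residue field has characteristic exponent $p$, then all projective modules over the constant $G$-Tambara functor $\ul{\mathcal{O}}$ are free if and only if $G$ is a $p$-group.
\end{corollary}

\begin{proof}
By \cite[Theorem C]{Chan}, a projective $T$-module $P$ is free as soon as $P/\mf{m}P$ is free over $T/\mf{m}$. This gives the first claim. The functor $\ul{\mathcal{O}}$ is local and multiplicatively cohomological, and its residue field is constant at the residue field of $\mathcal{O}$ \cite[Sections 5 and 6]{Chan}. For this Tambara field $I=D=G$, so the conditions hold when $G$ is a $p$-group. Otherwise $G$ has a nontrivial subgroup whose order is invertible in $\mathcal{O}$. The idempotent of Lemma~\ref{lem:pgroup} then gives a nonzero summand of $\mathcal{O}\{G\}$ with no nonzero map to $\mathcal{O}$, and hence a projective module which is not free.
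\end{proof}

\begin{remark}\label{rem:comparison}
Let $G$ be cyclic of prime power order. If $I$ is neither trivial nor all of $G$, then $I/e$ is not the restriction of a $G$-set. Theorem~\ref{thm:D} thus says that all projective $F$-modules are free exactly when either $I=e$, or $I=G$ and the characteristic divides $|G|$. For example, let $C_4$ act on $\bbF_4$ through the Frobenius and take $F=\FP(\bbF_4)$. Then $F_{C_4/e}\cong P\oplus P$, where $P(C_4/e)$ is two-dimensional with a nontrivial action of $C_2\leq C_4$. Since $C_2$ acts trivially on every $C_4$-set with two elements, $P$ is not free.

The freeness statement of \cite[Theorem E]{CW}, in the form quoted in \cite{Chan}, therefore requires these additional hypotheses. Similarly, \cite[Theorem D]{Chan} requires the residue characteristic to be $p$. The application there to $\ul{\bbZ}_p$ is unaffected, and Corollary~\ref{cor:local} extends it to all $p$-groups.
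\end{remark}

\begin{thebibliography}{99}

\bibitem{BFL} A. Bartels, F. T. Farrell, and W. L\"uck, \emph{The Farrell--Jones conjecture for cocompact lattices in virtually connected Lie groups}, J. Amer. Math. Soc. 27 (2014), 339--388.

\bibitem{BLR} A. Bartels, W. L\"uck, and H. Reich, \emph{On the Farrell--Jones conjecture and its applications}, J. Topol. 1 (2008), 57--86.

\bibitem{BR} A. Bartels and H. Reich, \emph{Coefficients for the Farrell--Jones conjecture}, Adv. Math. 209 (2007), 337--362.

\bibitem{BH} H. Bass and W. Haboush, \emph{Some equivariant $K$-theory of affine algebraic group actions}, Comm. Algebra 15 (1987), 181--217.

\bibitem{Bouc} S. Bouc, \emph{Green functors and $G$-sets}, Lecture Notes in Math. 1671, Springer, 1997.

\bibitem{BSW} S. Bouc, R. Stancu, and P. Webb, \emph{On the projective dimensions of Mackey functors}, Algebr. Represent. Theory 20 (2017), 1467--1481.

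\bibitem{Brun} M. Brun, \emph{Witt vectors and equivariant ring spectra applied to cobordism}, Proc. Lond. Math. Soc. 94 (2007), 351--385.

\bibitem{Chan} D. Chan, \emph{Multiplicatively cohomological Tambara functors}, arXiv:2608.23973.

\bibitem{CW} D. Chan and N. Wisdom, \emph{The algebraic $K$-theory of Green functors}, arXiv:2508.14207.

\bibitem{FH} F. T. Farrell and W.-C. Hsiang, \emph{A formula for $K_1R_\alpha[T]$}, Proc. Sympos. Pure Math. 17, Amer. Math. Soc., 1970, 192--218.

\bibitem{FMJ} G. Freudenburg and L. Moser-Jauslin, \emph{A nonlinearizable action of $S_3$ on $\bbC^4$}, Ann. Inst. Fourier 52 (2002), 133--143.

\bibitem{Isaacs} I. M. Isaacs, \emph{Character theory of finite groups}, Academic Press, 1976.

\bibitem{Knop} F. Knop, \emph{Nichtlinearisierbare Operationen halbeinfacher Gruppen auf affinen R\"aumen}, Invent. Math. 105 (1991), 217--220.

\bibitem{LMT} T. Le, J. Moori, and H. P. Tong-Viet, \emph{On a generalization of $M$-group}, J. Algebra 374 (2013), 27--41; arXiv:1206.5067.

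\bibitem{MMP91} M. Masuda, L. Moser-Jauslin, and T. Petrie, \emph{Equivariant algebraic vector bundles over representations of reductive groups: applications}, Proc. Nat. Acad. Sci. U.S.A. 88 (1991), 9065--9066.

\bibitem{MMP96} M. Masuda, L. Moser-Jauslin, and T. Petrie, \emph{The equivariant Serre problem for abelian groups}, Topology 35 (1996), 329--334.

\bibitem{MP} M. Masuda and T. Petrie, \emph{Stably trivial equivariant algebraic vector bundles}, J. Amer. Math. Soc. 8 (1995), 687--714.

\bibitem{Nakaoka} H. Nakaoka, \emph{Ideals of Tambara functors}, Adv. Math. 230 (2012), 2295--2331.

\bibitem{OS} M. Ojanguren and R. Sridharan, \emph{Cancellation of Azumaya algebras}, J. Algebra 18 (1971), 501--505.

\bibitem{Quillen} D. Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. 36 (1976), 167--171.

\bibitem{Schwarz} G. W. Schwarz, \emph{Exotic algebraic group actions}, C. R. Acad. Sci. Paris S\'er. I Math. 309 (1989), 89--94.

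\bibitem{Stafford} J. T. Stafford, \emph{Stably free, projective right ideals}, Compositio Math. 54 (1985), 63--78.

\bibitem{Strickland} N. Strickland, \emph{Tambara functors}, arXiv:1205.2516.

\bibitem{Suslin} A. A. Suslin, \emph{Projective modules over polynomial rings are free}, Dokl. Akad. Nauk SSSR 229 (1976), 1063--1066.

\bibitem{Tambara} D. Tambara, \emph{On multiplicative transfer}, Comm. Algebra 21 (1993), 1393--1420.

\bibitem{Wisdom} N. Wisdom, \emph{The $K$-theory of finite Tambara fields: away from $p$}, arXiv:2604.09954.

\bibitem{Yoshida} T. Yoshida, \emph{On $G$-functors (II): Hecke operators and $G$-functors}, J. Math. Soc. Japan 35 (1983), 179--190.

\end{thebibliography}

\end{document}
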